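\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\title[Mean curvature motion of three-dimensional Ising droplets]
{A consistency-stability approach to the mean curvature motion of
three-dimensional Ising droplets at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

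\begin{document}

\begin{abstract}
We prove that droplets of the three-dimensional Ising model, under the
zero-temperature Glauber dynamics and in the diffusive scaling, move by an
anisotropic mean curvature flow in the level set sense. The initial shape is
arbitrary, and the convergence holds almost surely and for all times. As a
consequence, the lifetime of a convex droplet of size $N$, divided by $N^2$,
converges to a positive and finite constant. The proof is a
consistency-stability argument. It uses neither block estimates nor a
spectral gap.
\end{abstract}

\maketitle
\tableofcontents

\section{The general method}

We study a droplet of one phase immersed in the other for the Ising model on
$\Z^3$, under the Glauber dynamics at zero temperature. The prediction, which
goes back to Lifshitz~\cite{Lif62} and was made precise by
Spohn~\cite{Spo93}, is that on the diffusive scale the boundary of the droplet
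follows a deterministic anisotropic mean curvature flow. In particular, a
droplet of size $N$ should disappear at a time asymptotic to a constant times
$N^2$. In dimension two this was proved by Lacoin, Simenhaus and
Toninelli~\cite{LST14,LST15}. In dimension three, Caputo, Martinelli,
Simenhaus and Toninelli~\cite{CMST11} placed the lifetime of a cube between
$N^2/(C\log N)$ and $CN^2(\log N)^C$, improving on~\cite{FSS02}. For monotone
interfaces, that is lozenge tilings, mixing on the diffusive scale up to
subpolynomial factors is proved in~\cite{CMT12,AT26}, and Laslier and
Toninelli~\cite{LT17,LT18} derived the limit equation of a modified dynamics
satisfying a gradient condition. To our knowledge, neither the scaling limit
of a three-dimensional droplet nor the convergence of its rescaled lifetime
was known. We prove both.

We follow the idea of Menegaki and Mouhot~\cite{MM22} (see
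also~\cite{MMM24}): estimate the consistency error only on an explicit ansatz
close to local equilibrium, and transfer it to the true process through a
stability property given by a coupling. Their coupling contracts an $\ell^1$
distance. Ours preserves the order, so that the abstract argument takes the
form given by Barles and Souganidis~\cite{BS91}, which was applied to
long-range Ising models in~\cite{KS95}. There are two obstacles. First, the
model is not of gradient type. Second, a closed surface necessarily has
normals with a vanishing coordinate. There the local equilibria are frozen,
the dynamics is irreversible and the limit equation is singular. We give the
method for an abstract flow and then check its assumptions for the Ising
model.

\subsection{Set up and notation}

Microscopic sites are denoted by $z\in\Z^3$ and macroscopic points by
$u\in\R^3$. A \emph{configuration} is a function $\eta:\Z^3\to\R$ which is
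constant outside a finite set. A \emph{droplet} is a set whose indicator is a
configuration. The dynamics is a random flow $\eta_t=\Phi_{s,t}\eta_s$. Given
initial configurations $\eta^N_0$, we set
\[
 f^N(t,z/N):=\eta^N_{N^2t}(z).
\]
Suprema and limits of $f^N$ are always taken along lattice points.

A vector $P\in\R^3$ is \emph{regular} if $P_1P_2P_3\ne0$. The macroscopic
evolution is a level set equation~\cite{CGG91,ES91}
\begin{equation}\label{eq:pde}
 \partial_tf=F(\nabla f,\nabla^2f),
\end{equation}
where $F(P,X)$ is defined only for regular $P$. A bounded upper
semicontinuous function $f$ on $[0,\infty)\times\R^3$ is a
\emph{subsolution} if the following holds whenever $\psi$ is smooth and
$f-\psi$ has a local maximum at a point $(t,u)$ with $t>0$:
\begin{itemize}
\item[(a)] if $\nabla\psi(t,u)$ is regular, then
 $\partial_t\psi\le F(\nabla\psi,\nabla^2\psi)$ at $(t,u)$;
\item[(b)] if $\psi=a(t)+K\sum_i(u_i-u_i')^4$ with $K>0$, $u'\in\R^3$, and
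 $\nabla\psi(t,u)$ is not regular, then $a'(t)\le0$.
\end{itemize}
We call $f$ a \emph{supersolution} if $-f$ is a subsolution. A
\emph{solution} is a function which is both, and which is constant outside
$[0,\infty)\times B$ for some cube $B$.

\subsection{Abstract assumptions}\mbox{}\smallskip

\noindent\textbf{(H0) Local structure.} On regular $P$ and symmetric $X$, the
function $F$ is continuous, non-decreasing in $X$, and
$F(-P,-X)=-F(P,X)$.\smallskip

\noindent\textbf{(H1) Microscopic stability.} The flow preserves the
pointwise order, and commutes with $\eta\mapsto\theta\circ\eta$ for every
non-decreasing $\theta$. A configuration equal to a constant outside a cube
remains so. The conjugate flow $\eta\mapsto-\Phi(-\eta)$ has the same law as
$\Phi$.\smallskip

\noindent\textbf{(H2) Macroscopic stability.} Let $f$ be a subsolution and
$g$ a supersolution, equal to the same constant outside $[0,\infty)\times B$
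for a cube $B$. If $f\le g$ at time $0$, then $f\le g$ at all
times.\smallskip

\noindent\textbf{(H3) Consistency.}
\begin{itemize}
\item[(a)] \emph{Regular normals.} Let $\cQ',\cQ$ be compact boxes of
 $(0,\infty)\times\R^3$, with $\cQ'$ in the interior of $\cQ$. Let $\psi$ be
 smooth, with $\nabla\psi$ regular and
 $\partial_t\psi>F(\nabla\psi,\nabla^2\psi)$ on $\cQ$. For $N$ large and any
 initial configuration, with probability at least $1-N^{-2}$,
 \[
  \sup_{\cQ}(f^N-\psi)=\sup_{\cQ\setminus\cQ'}(f^N-\psi).
 \]
\item[(b)] \emph{Singular normals.} There is $C_0\ge2$ such that the
 following holds for $0<\tau<1/C_0$ and $M$ large. Start the flow at any time
 from a cube of side $2M$. With probability at least $1-e^{-M^{1/3}}$, during
 a time $\tau M^2$ the droplet keeps every site of the cube which is at
 distance more than $C_0\tau^2M$ from all faces, and at distance more than
 $M/2$ from two opposite faces.
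\end{itemize}
Part (b) says that the middle of an edge recedes by $O(\tau^2)$ in a
macroscopic time $\tau$: its initial speed is zero.

\subsection{The abstract result}

\begin{theorem}\label{thm:abs}
Assume {\bf(H0)}--{\bf(H3)}. Let $f_0$ be continuous on $\R^3$ and constant
outside a compact set, and let $\eta_0^N(z)=f_0(z/N)$. Then \eqref{eq:pde}
has a unique solution $f$ with initial datum $f_0$, and almost surely
$f^N\to f$ uniformly on $[0,T]\times\R^3$ for every $T$.
\end{theorem}

\section{Concrete application}

\subsection{The Ising dynamics}

Each site of $\Z^3$ carries two independent Poisson clocks of rate one,
labelled $+$ and $-$. When a clock rings at $z$, the site belongs to the
droplet afterwards if at least four of its six neighbours do, and does not if
at most two do. In case of a tie it belongs to the droplet if and only if the
label is $+$. This is the zero-temperature heat-bath dynamics, with updates
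at rate $2$. We extend it to real configurations: at a $+$ ring $\eta(z)$
becomes the third largest of the six neighbouring values, and at a $-$ ring
the fourth largest. This is a version of the median process of~\cite{DS20}.

\subsection{The limit equation}

Let $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$. The edges $(x,x+e_k)$ make
$\Z^2$ a triangular lattice. A \emph{height function} is a map
$h:\Z^2\to\Z$ such that
\[
 h(x+e_1)-h(x),\qquad h(x+e_2)-h(x),\qquad 1+h(x+e_3)-h(x)
\]
belong to $\{0,1\}$ for all $x$. The edge $(x,x+e_k)$ is \emph{marked} if the
$k$-th quantity is $1$. Every triangle has exactly one marked edge, so the
marks describe a lozenge tiling. With $\one=(1,1,1)$, the set
\begin{equation}\label{eq:ideal}
 I(h):=\{\,n\one-(x_1,x_2,0)\ :\ x\in\Z^2,\ n<h(x)\,\}
\end{equation}
is a down-set of $\Z^3$ for the coordinatewise order.

Let $U_x^\pm$ be the set of $h$ such that $h\pm1_x$ is a height function. We
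call this change a \emph{flip}. Thus $U_x^+$ means that the three edges
$(x,x+e_k)$ are marked, and the flip moves these marks to $(x-e_k,x)$. A
\emph{local function} $G$ depends on finitely many marks. We write
$G_x(h):=G(h(\cdot+x))$, and $\nabla_xG(h):=G(h+1_x)-G(h)$ on $U_x^+$.

Let $\cT:=\{\rho\in(0,1)^3:\rho_1+\rho_2+\rho_3=1\}$. We identify $\rho$ with
the slope $(\rho_1,\rho_2)$. For $\rho\in\cT$ there is a unique ergodic Gibbs
measure $\nu_\rho$ on tilings in which the marks of direction $e_k$ have
density $\rho_k$, and it depends continuously on $\rho$ for the weak
topology~\cite{She05,KOS06}. Here ``Gibbs'' means that the heights in a finite
set are uniform given the others. Since flips connect all the fillings of a
finite set, this is equivalent to invariance under each flip
$U_x^+\to U_x^-$. The \emph{mobility} is the Green--Kubo coefficient
\begin{equation}\label{eq:mu}
 \mu(\rho):=\inf_{G\text{ local}}\
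 \nu_\rho\Big[1_{U_0^+}\Big(1+\sum_{x\in\Z^2}\nabla_0G_x\Big)^2\Big].
\end{equation}
The Hessian $\sigma''(\rho)$ of the surface tension of tilings is the
positive definite $2\times2$ matrix given by
\[
 \kappa\cdot\sigma''(\rho)\kappa=\pi\cot(\pi\rho_1)\kappa_1^2
 +\pi\cot(\pi\rho_2)\kappa_2^2+\pi\cot(\pi\rho_3)(\kappa_1+\kappa_2)^2 .
\]
For regular $P$ let $\rho_k:=|P_k|/|P|_1$ and $s_k:=\operatorname{sign}P_k$,
and let $\mathbf t_k:=\rho_ks-s_k\hat e_k$, where $(\hat e_k)$ is the basis
of $\R^3$. These three vectors are orthogonal to $P$ and have sum zero. We set
\begin{equation}\label{eq:F}
 F(P,X):=\mu(\rho)\sum_{k=1}^3\pi\cot(\pi\rho_k)\,\mathbf t_k\cdot X\mathbf t_k
 =\mu(\rho)\sum_{i,j=1}^2\sigma''_{ij}(\rho)\,\mathbf t_i\cdot X\mathbf t_j .
\end{equation}

\begin{theorem}[Mean curvature motion]\label{thm:mcf}
The mobility $\mu$ is continuous and positive on $\cT$. Let $f_0$ be
continuous, and equal to a negative constant outside a compact set. Then
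\eqref{eq:pde}--\eqref{eq:F} has a unique solution $f$ with initial datum
$f_0$. Let $D^N_s$ be Ising droplets such that, for every $\delta>0$ and $N$
large,
\begin{equation}\label{eq:incl}
 \{z: f(t,z/N)\ge\delta\}\subset D^N_{N^2t}\subset\{z: f(t,z/N)\ge-\delta\}
\end{equation}
holds at $t=0$. Then almost surely, for all $\delta,T>0$ and $N$ large,
\eqref{eq:incl} holds for all $t\le T$.
\end{theorem}

For a general shape the zero level set of $f$ may have positive volume, and
\eqref{eq:incl} then gives no information inside it. This does not happen for
star-shaped droplets.

\begin{theorem}[The Lifshitz constant]\label{thm:life}
Let $\mathcal K=\{\gamma\le1\}$, where $\gamma$ is continuous, positively
$1$-homogeneous and positive off the origin. For instance, $\mathcal K$ may be
any compact convex neighbourhood of the origin. Let $f$ be the solution with
datum $\max(1-\gamma,-1)$. Then $\{f=0\}$ has Lebesgue measure zero in
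space-time. The extinction time $T_N$ of the droplet $N\mathcal K\cap\Z^3$
satisfies, almost surely,
\[
 \frac{T_N}{N^2}\longrightarrow
 t_*(\mathcal K):=\sup\{t:\max f(t,\cdot)\ge0\}\in(0,\infty).
\]
\end{theorem}

\begin{remark}
By \cite[Lemma~1]{CMST11}, Theorem~\ref{thm:life} implies cutoff for the
Ising model in $\{-N,\dots,N\}^3$ with plus boundary condition, at inverse
temperature at least $C\log N$ with $C$ large. With updates at rate one, the
mixing time is asymptotic to $2t_*([-1,1]^3)N^2$ at every precision. Unlike
\cite{MM22}, we obtain no rate of convergence.
\end{remark}

\section{The abstract strategy}\label{sec:abs}

We prove Theorem~\ref{thm:abs}. By the Borel--Cantelli lemma we may assume
that each of the following holds for $N$ large, for the flow and for its
conjugate:
\begin{itemize}
\item {\bf(H3)}(a), for given rational boxes and a given rational polynomial
 $\psi$;
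\item {\bf(H3)}(b), for given rational $\tau,R$ and $M=\lfloor RN\rfloor$,
 simultaneously for all cubes within distance $N^2$ of the origin and all
 integer starting times up to $N^3$.
\end{itemize}
Let $\overline f(t,u)$ be the upper limit of $f^N(t',u')$ as $N\to\infty$ and
$(t',u')\to(t,u)$, and let $\underline f$ be the lower limit.

\emph{Step 1: $\overline f$ satisfies {\rm(a)}.} Suppose that (a) fails at
some point. Adding a quartic term to $\psi$, we make the maximum strict.
Choose small rational boxes $\cQ'\subset\cQ$ around the point, such that the
hypothesis of {\bf(H3)}(a) holds and the maximum of $\overline f-\psi$ on the
closure of $\cQ\setminus\cQ'$ is smaller than its value at the point. These
properties persist when $\psi$ is replaced by a rational polynomial close to
it in $C^2$. Letting $N\to\infty$ in {\bf(H3)}(a) gives a contradiction. This
step applies to any uniformly bounded sequence of initial configurations.

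\emph{Step 2: $\overline f$ satisfies {\rm(b)}.} Let $\psi$ be as in (b), and
let $\overline f-\psi$ have a local maximum equal to $0$ at $(t_*,u_*)$. One
coordinate of $u_*-u'$ vanishes, say the first. Suppose $a'(t_*)>0$. Take
$R=j^{-2}$ and $\tau=j^{-3}$ with $j$ a large integer. Let $B$ be a cube of
side $2R$, centred at $u_{*,1}$ in the first direction. In the directions
$i=2,3$, place it so that $u_*$ lies inside at distance $2C_0\tau^2R$ from one
face, and $B$ extends from there towards $u_i'$ (either way if
$u_{*,i}=u'_i$). On $B$ we have
\[
 \psi(t,\cdot)\le\psi(t,u_*)+O(R^4+\tau^2R)=\psi(t,u_*)+O(j^{-8}).
\]
Since $\tau R^2=j^{-7}$, for $j$ large there is $c<\overline f(t_*,u_*)$ such
that $\overline f<c$ on $B$ at time $t_*-\tau R^2/2$. For $N$ large, the set
$\{\eta^N<c\}$ therefore contains a lattice cube approximating $NB$, at an
integer time nearest to $N^2(t_*-\tau R^2/2)$. By {\bf(H1)} this set is a
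droplet of the conjugate flow. By {\bf(H3)}(b), $f^N<c$ in a fixed
neighbourhood of $(t_*,u_*)$, which is a contradiction.

\emph{Step 3: conclusion.} If $f_0(u)<c$, then $f_0<c$ on a cube centred at
$u$, and {\bf(H3)}(b) gives $f^N<c$ near $(0,u)$. Hence
$\overline f(0,\cdot)\le f_0$. By conjugation, $\underline f$ is a
supersolution with $\underline f(0,\cdot)\ge f_0$. Both are equal to the same
constant outside a cube, so {\bf(H2)} gives $\overline f\le\underline f$.
Thus $\overline f=\underline f$ is a solution and the convergence is locally
uniform. By {\bf(H2)} the solution is unique, and therefore
deterministic.\qed

\section{Proof for the Ising model}

\subsection{Local equilibrium structure -- (H0)}

The only point of {\bf(H0)} which is not evident from \eqref{eq:F} is the
continuity of $\mu$. We prove it here, together with the equilibrium
estimates needed for {\bf(H3)}(a). Constants are locally uniform in
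$\rho\in\cT$. A \emph{line} is a closed lattice line of the torus
$\Z^2/L\Z^2$ in one of the directions $e_k$, and $\mathsf n(J)$ is the number
of marks in a set $J$ of edges.

\begin{lemma}\label{lem:torus}
For $L$ large there is $q=q(\rho,L)\in L^{-1}\Z^2$ with $|q-\rho|\le C/L$ and
the following property. Let $\pi_L$ be the uniform measure on the height
functions, modulo constants, for which $h-q\cdot x$ is $L$-periodic. For
every subset $J$ of a line of direction $e_k$,
\begin{equation}\label{eq:easy}
 \pi_L(\mathsf n(J)=0)\le Ce^{-c|J|},\qquad
 \pi_L\big(|\mathsf n(J)-\rho_k|J||\ge s+C\big)\le Ce^{-2s^2/L}.
\end{equation}
If $J$ is a union of $m$ disjoint arcs and $s\ge C\log^2L$, then
\begin{equation}\label{eq:gauss}
 \pi_L\big(|\mathsf n(J)-\rho_k|J||\ge ms\big)\le Ce^{-cms^2/\log L}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Domination by determinantal laws.} Consider all the tilings of the
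torus, with weight $a_k$ proportional to $\sin\pi\rho_k$ for each mark of
direction $e_k$. By symmetry take $k=1$, normalise $a_1=1$, and call $Z$ the
partition function. From one line to the next, each unmarked edge moves by
$0$ or $1$, with weight $a_3$ or $a_2$, without collision. For $n$ unmarked
edges the transfer matrix is thus the $n$-th exterior power of
$a_3+a_2\mathsf S$, where $\mathsf S$ is the cyclic shift with sign
$(-1)^{n+1}$ across the seam. Let $\Omega_\pm$ be the set of $L$-th roots of
$\pm1$ and $\zeta_\omega:=(a_3+a_2\omega)^L$. Diagonalising, the probability
that the unmarked set of a line is $Y$, with $|Y|=n$, equals
\[
 Z^{-1}\sum_{\Gamma}\prod_{\omega\in\Gamma}\zeta_\omega\,
 \big|\det(L^{-1/2}\omega^x)_{\omega\in\Gamma,\,x\in Y}\big|^2,
\]
where $\Gamma$ runs over the $n$-subsets of the relevant $\Omega_\pm$. Recall
from~\cite{HKPV06} that a determinantal law with Hermitian kernel $K$ is the
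mixture of projection laws obtained by keeping each eigenvector independently
with probability its eigenvalue. Recall also that the number of points in $J$
is then a sum of independent Bernoulli variables, whose parameters are the
eigenvalues of the restriction $K_J$. Taking moduli, the law of the marks is
at most $Z^{-1}(Z_+\mathbb P_++Z_-\mathbb P_-)$. Here
$Z_\pm:=\prod_{\Omega_\pm}(1+|\zeta_\omega|)$, and $\mathbb P_\pm$ is
determinantal with a kernel $K$ which is diagonal in the Fourier basis
$\Omega_\pm$, with eigenvalues $(1+|\zeta_\omega|)^{-1}$.

By the law of cosines $|a_3+a_2e^{i\phi}|=1$ at $\phi_0=\pi(1-\rho_1)$, and
by monotonicity $|\log|\zeta_{e^{i\phi}}||\ge cL\,||\phi|-\phi_0|$ for
$|\phi|\le\pi$. For either sign $\epsilon$ we have
$|\prod_{\Omega_\pm}(1+\epsilon\zeta_\omega)|\le Z$. Indeed this product is a
signed sum of traces of $L$-th powers of exterior powers, whose entries are
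bounded in modulus by those of the transfer matrices. Choose $\epsilon$ so
that $|1+\epsilon\zeta_\omega|^2\ge(1+|\zeta_\omega|)^2/2$ for the conjugate
pair of roots nearest to $e^{\pm i\phi_0}$. For the other roots use
$|1+\epsilon\zeta|\ge(1+|\zeta|)\tanh(\frac12|\log|\zeta||)$. This gives
$Z\ge cZ_\pm$.

The eigenvalues of $K$ are within $Ce^{-cj}$ of those of the projection
$\widetilde K$ on the arc $|\phi|>\phi_0$, where $j$ is the number of roots
separating $\omega$ from the nearer end of the arc. So
$K(x,x)=\rho_1+O(1/L)$, and the total number of marks on a line has bounded
variance. By Chebyshev's inequality in two directions, some slope $q$ with
$|q-\rho|\le C/L$ has probability at least $c$. Conditioning on it gives
$\pi_L$. It is therefore enough to prove the bounds under $\mathbb P_\pm$,
where \eqref{eq:easy} follows from the Bernoulli representation.

\emph{The Gaussian bound.} Let $J$ be one arc and $\lambda\ge\log L$. We claim
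that at most $C\lambda\log L$ eigenvalues of $K_J-K_J^2$ exceed
$e^{-2\lambda}$. Up to an error $Ce^{-cR}$ in norm, $K-\widetilde K$ has rank
at most $CR$. Moreover $\widetilde K_J-\widetilde K_J^2=\mathsf B\mathsf B^*$,
where $\mathsf B$ is the $J\times J^c$ block of $\widetilde K$. Summing a
geometric series,
\[
 \mathsf B(x,y)=\frac{\alpha_x\beta_y-\alpha'_x\beta'_y}{L(w_x-w_y)},\qquad
 w_x:=e^{2\pi ix/L},
\]
with factors $\alpha,\beta,\alpha',\beta'$ of modulus one. Split $J$
dyadically into $O(\log L)$ arcs, each containing a point $x'$ such that
$|w_x-w_{x'}|\le\frac12|w_y-w_{x'}|$ for $x$ in that arc and $y\notin J$.
Expand $(w_x-w_y)^{-1}$ to order $R$ around $w_{x'}$. This shows that
$\mathsf B$ is within $CL2^{-R}$ of a matrix of rank $CR\log L$. The claim
follows with $R=C\lambda$.

In $\log\E\,e^{\pm\lambda(\mathsf n(J)-\E\mathsf n(J))}$, each exceptional
Bernoulli variable contributes at most $\lambda$, and each other one at most
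$Ce^{-\lambda}$. The total is at most $C\lambda^2\log L$. For a union of $m$
arcs, Fischer's inequality applied to the positive definite matrix
$1+(e^{\pm\lambda}-1)K_J$ bounds the Laplace transform by the product of those
of the arcs. Taking $\lambda=cs/\log L$ gives \eqref{eq:gauss}.
\end{proof}

In particular, with $\pi_L$-probability at least $1/2$ the height function
normalised by $h(0)=0$ is \emph{flat}, meaning that
$|h-q\cdot x|\le\log^3L$ everywhere.

From now on $A=A_L$ is an amplitude with $L^{1/30}\le A\le L^{1/20}$. Let
$\rho_L\to\rho\in\cT$ and define $\pi_L$ with $\rho_L$. A sequence of
probability measures $\lambda_L$ is \emph{tame} if
$\lambda_L(B)\le e^{CA^2}\pi_L(B)^{1/2}$ for all events $B$. If
$A^{-2}\log\pi_L(B_L)\to-\infty$, then $\lambda_L(B_L)\le e^{-A^2}$ for $L$
large. We call such events \emph{negligible}.

\begin{lemma}\label{lem:tame}
Let $\lambda_L$ be tame.
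\begin{itemize}
\item[(i)] For $G$ local and $\psi$ continuous on $\T^2=\R^2/\Z^2$,
 $L^{-2}\sum_x\psi(x/L)\lambda_L(G_x)\to\nu_\rho(G)\int\psi$.
\item[(ii)] Outside a negligible event, for all $n\ge n_0$ each line has at
 most $Ln^{-5}$ maximal runs of $n$ or more unmarked edges.
\item[(iii)] Fix $\eps,\delta\in(0,1)$, and let $m=\lceil\log^2L\rceil$ and
 $\ell=\lfloor\delta L/m\rfloor$. Outside a negligible event, for all $x_0$
 the averages of $h-q\cdot x$ over the square $x_0+[0,m\ell)^2$ and over the
 grid $x_0+\ell\{0,\dots,m-1\}^2$ differ by at most $\eps A$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\nu$ be a local limit point of the average of the translates of
$\lambda_L$. Take sites $x$ at mutual distance larger than a constant
depending on $G$. Under $\pi_L$, given the other heights, the variables
$G_x1_{U_x^+}-G_x(\cdot-1_x)1_{U_x^-}$ are independent, bounded and centred.
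The torus is a union of boundedly many such sets of sites. By Hoeffding's
inequality the spatial average of these variables is smaller than any given
$\eps$ outside a negligible event. So $\nu$ is invariant under flips, and is
a Gibbs measure.

Next cut a line into blocks of fixed length $\ell$, and apply \eqref{eq:easy}
with $s=L/\sqrt\ell$ to the at most $2^{L/\ell+1}$ unions of blocks. Outside
a negligible event, the absolute deviations of the blocks add up to at most
$2L/\sqrt\ell+C$, on every line and for every position of the cuts. Hence
$\nu|h(\ell e_k)-h(0)-\rho_k\ell|\le2\sqrt\ell$ for $k=1,2$. So all ergodic
components of $\nu$ have slope $\rho$, and $\nu=\nu_\rho$. Finally, for
$\psi\ge0$ any limit point of the weighted average is translation invariant
and bounded by $\|\psi\|_\infty\nu_\rho$. By ergodicity it equals
$(\int\psi)\nu_\rho$.

(ii) With $r=\lfloor Ln^{-5}\rfloor+1$, a violation on a given line has
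probability at most $C\binom Lr e^{-cnr}\le C(en^5e^{-cn})^r\le Ce^{-cnr/2}$.
We have $nr\ge L^{1/5}\gg A^2$.

(iii) The square is a union of translates of the grid. Move the grid first
horizontally and then vertically. Each of these two moves changes the average
by a mean of terms $(\mathsf n(J)-q_k|J|)/m$, where $J$ is a union of $m$
disjoint arcs of a line. By \eqref{eq:gauss} the failure has probability at
most $L^Ce^{-c\eps^2A^2\log L}$.
\end{proof}

A \emph{form} is an element of $\cH:=L^2(U_0^+,\nu_\rho)$. We regard $\xi_x(h)$
as its value on the edge from $h$ to $h+1_x$, and extend it by zero off
$U_x^+$. The \emph{exact} forms are $\mathrm dG:=\sum_x\nabla_0G_x$ with $G$
local. Call $x$ \emph{distant} if it is neither $0$ nor a neighbour of $0$.
For such $x$, set
\[
 \curl_x\xi:=\nabla_x\xi_0-\nabla_0\xi_x\quad\text{on }U_0^+\cap U_x^+ .
\]
A form is \emph{closed} if all its curls vanish, and \emph{harmonic} if it is
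closed and orthogonal to the exact forms. Exact forms and the constant $1$
are closed. The orthogonal complement of the closed forms is the closed span
of the \emph{cycles} $\curl_x^*G$ with $G$ local. Cycles are local functions
which do not depend on $\rho$. On the torus, the divergence of a family
$\omega=(\omega_x)$ is
\[
 \dv\omega(h):=\sum_x\big[\omega_x(h)1_{U_x^+}(h)-\omega_x(h-1_x)1_{U_x^-}(h)\big].
\]

We need three special forms. For $h\in U_x^+$, let $r^+\ge1$ be the largest
number of successive upward flips that can be made at $x,x-e_k,\dots$, and
$r^-\ge0$ the largest number of successive downward flips that can be made at
$x+e_k,x+2e_k,\dots$ Both sequences move the mark of $(x,x+e_k)$ along its
line. Set $j_x^k:=r^+(r^-+1)$. This is the flow of the growth process
of~\cite{Ton17}, and the identity \eqref{eq:wilson} below is the one behind
\cite{LRS01,Wil04}. Let $\ell_1=(0,1)$, $\ell_2=(1,0)$, $\ell_3=(1,-1)$, so
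that $\ell_k\cdot e_k=0$.

\begin{lemma}\label{lem:flow}
If $\psi(x)$ is the cosine or the sine of $2\pi n\,\ell_k\cdot x/L$ with
$n\in\Z$, then on the torus
\begin{equation}\label{eq:wilson}
 \dv(\psi j^k)=-4\sin^2(\pi n/L)\sum_x\psi(x)\,(h(x)-q\cdot x).
\end{equation}
Outside the event of Lemma~\ref{lem:tame}{\rm(ii)}, the values of $j^k$ on the
edges leaving or entering $h$ are at most $L$, and those exceeding $K$ have
sum of squares at most $CL^2K^{-1/2}$. Moreover $j^k\in\cH$ is orthogonal to
the exact forms, and
\begin{equation}\label{eq:mk}
 m_k:=\langle j^k,1\rangle=\big(\ell_k\cdot\sigma''(\rho)\ell_k\big)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry take $k=1$, and let $z_n(i):=\max\{x_1:h(x_1,i)\le n\}$ be the
positions of the marks on the line $x_2=i$. Given the other lines, $z_n(i)$
ranges between
\[
 z_n^-:=\max(z_n(i+1),z_{n-1}(i-1)+1)\quad\text{and}\quad
 z_n^+:=\min(z_n(i-1),z_{n+1}(i+1)-1).
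\]
Its contribution to the divergence is
$r^+(r^-+1)-(r^++1)r^-=2z_n(i)-z_n^--z_n^+$, where $r^+=z_n(i)-z_n^-$ and
$r^-=z_n^+-z_n(i)$. Now $z_{n+1}^-+z_n^+=z_{n+1}(i+1)+z_n(i-1)$. Summing over
a period in $n$, the line contributes the discrete Laplacian in $i$ of
$-\sum_nz_n(i)$. This last quantity differs from $\sum_{x_1=0}^{L-1}h(x_1,i)$
by a constant. Summation by parts gives \eqref{eq:wilson}.

If a mark lies between unmarked runs of lengths $n'$ and $n''$, its values of
$j^k$ are at most $(n'+1)(n''+1)$. The two bounds follow by summing with
Lemma~\ref{lem:tame}(ii). Since $\min(j^k,K)$ is local,
Lemma~\ref{lem:tame}(i) for $\lambda_L=\pi_L$ then gives
\begin{equation}\label{eq:ui}
 \nu_\rho\big[(j^k)^2;\,j^k>K\big]\le CK^{-1/2}.
\end{equation}
By \eqref{eq:wilson} with $n=0$ we have $\dv j^k=0$. Integrating against
$L^{-2}\sum_xG_x$ under $\pi_L$ and letting $L\to\infty$ gives
$\langle j^k,\mathrm dG\rangle=0$.

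Finally, let each mark of direction $e_1$ jump at rate one to each admissible
position in the direction $-e_1$. Given its admissible interval the position
of a mark is uniform, so $m_1$ is the mean rate at which $h(0)$ increases
under $\nu_\rho$. Chhita and Ferrari~\cite{CF17} proved that this rate is
$\sin(\pi\rho_2)\sin(\pi\rho_3)/(\pi\sin\pi\rho_1)$, which is the inverse of
$\pi\cot\pi\rho_2+\pi\cot\pi\rho_3$.
\end{proof}

The next statement plays the role of Varadhan's theorem on closed
forms~\cite{Var93,BS21}, whose usual proofs need a sharp spectral gap. We
deduce it from monotonicity, through a discrete analogue of the positivity in
the Helffer--Sj\"ostrand representation~\cite{HS94}.

\begin{proposition}\label{prop:hodge}
The harmonic forms are the multiples of the orthogonal projection $\xi^*$ of
$1$ on them. We have $\|\xi^*\|^2=\langle\xi^*,1\rangle=\mu(\rho)>0$ and
$\langle\xi^*,j^k\rangle=m_k$. The function $\mu$ is continuous on $\cT$.
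\end{proposition}

\begin{proof}
\emph{Step 1: an identity.} Let $\mathcal L^0$ be the generator on $U_0^+$ of
the flips at distant sites, each at rate one. Define
\[
 \mathsf B\xi(h):=\sum_{x\sim0}\big[\xi_x(h+1_0)+\xi_x(h-1_x)1_{U_x^-}(h)\big],
 \qquad \mathsf W:=-\mathcal L^0+2-\mathsf B .
\]
The operator $\mathsf B$ is bounded, symmetric and preserves positivity. The
rates of $\mathcal L^0$ are bounded and of finite range, so local functions
are a core for its self-adjoint realisation in $\cH$
\cite[Theorem~I.3.9]{Lig85}.

Let $g$ be a local form and $G:=g-g(\cdot-1_0)1_{U_0^-}$. In
$-\mathrm dG=-\sum_x\nabla_0G_x$ the term $x=0$ is $2g$. The neighbours
contribute $-\mathsf Bg$, because two adjacent sites are never flippable in
the same direction. For distant $x$, substitute
$\nabla_0g_x=\nabla_xg_0-\curl_xg$. We obtain
\[
 -\mathrm dG=\mathsf Wg+\sum_{x\text{ distant}}
 \big[(\curl_xg)1_{U_x^+}-(\curl_xg)(\cdot-1_x)1_{U_x^-}\big],
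\]
and the sum is finite. Pair this with $\xi\in\cH$. The curl is antisymmetric
in its two sites, so invariance under flips and translations gives
\[
 \langle\xi,\mathsf Wg\rangle=-\langle\xi,\mathrm dG\rangle
 +\frac12\sum_{x\text{ distant}}\nu_\rho[\curl_x\xi\,\curl_xg].
\]
Moreover $-\langle g,\mathrm dG\rangle=\sum_x\nu_\rho[GG_x]\ge0$, since this
finite sum is a limiting variance per unit volume. Hence $\mathsf W\ge0$, and
every harmonic form belongs to $\ker\mathsf W$.

\emph{Step 2: the support is invariant.} Let $\xi\in\ker\mathsf W$. The
semigroup $e^{-t\mathsf W}$ is a contraction which preserves positivity. So
it fixes $|\xi|$, and $w:=\max(\xi,0)\in\ker\mathsf W$. Let
$w_\eps:=\min(w/\eps,1)$. The equality $\langle1-w_\eps,\mathsf Ww\rangle=0$
reads
\[
 \sum_{x\text{ distant}}\nu_\rho\big[1_{U_0^+\cap U_x^+}\nabla_xw_\eps\nabla_xw\big]
 +\langle1-w_\eps,\mathsf Bw\rangle=2\langle1-w_\eps,w\rangle\le2\eps .
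\]
All terms on the left are non-negative. Let $\eps\to0$. Almost surely, the
truth value of ``$\xi_x(h)>0$'', for $h\in U_x^+$, is unchanged by the
following moves:
\begin{enumerate}
\item a flip at a site which is neither $x$ nor a neighbour of $x$;
\item passing from $(h,x)$ to $(h+1_x,x')$, where $x'\sim x$ and
 $h+1_x\in U_{x'}^+$.
\end{enumerate}

\emph{Step 3: irreducibility.} Fix a typical $h$, and consider the class of
height functions which differ from it at finitely many sites. The property of
Step 2 holds on the whole class, because flips preserve $\nu_\rho$. Through
\eqref{eq:ideal}, a pair $(h',x)$ with $h'\in U_x^+$ is a down-set together
with a site $z$ that can be added to it. Two pairs with the same $z$ agree at
$x$ and at its neighbours. They are connected by moves (1), through the
minimum of the two height functions.

Since $h(x)=\rho\cdot x+o(|x|)$ with $\rho\in\cT$, every upper orthant meets
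$I(h)$ in a finite set, and every lower orthant meets its complement in a
finite set. So the class contains a down-set which agrees with any given
down-set on any given finite region. Take for the latter the complement of
$z+\mathbb N^3$. Then $z$ can be added, and each $z+\hat e_i$ can be added
next. Thus (2) links $z$ to $z+\hat e_i$, and all the pairs in the class are
connected. The truth value therefore defines a translation invariant event,
which is trivial by ergodicity. Applying this to $\pm\xi$, a non-zero
harmonic form has a strict constant sign. In particular a harmonic form
orthogonal to $1$ vanishes, so the harmonic forms are the multiples of
$\xi^*$.

\emph{Step 4: the mobility.} The form $1-\xi^*$ is in the closure of the
exact forms. This gives $\mu=\|\xi^*\|^2$ and
$\langle\xi^*,j^k\rangle=m_k>0$, hence $\mu>0$. The projection of $j^1$ on
the closed forms is $(m_1/\mu)\xi^*$. Therefore
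$\mu=\sup_{\mathsf c}m_1^2/\|j^1+\mathsf c\|^2$, over finite linear
combinations $\mathsf c$ of cycles. By \eqref{eq:ui} each ratio is continuous
in $\rho$, so $\mu$ is lower semicontinuous. It is upper semicontinuous by
\eqref{eq:mu}.
\end{proof}

\subsection{Microscopic stability -- (H1)}\label{sec:H1}

The third and fourth largest of six numbers are non-decreasing functions of
these numbers, and commute with non-decreasing maps. They are exchanged by
$\eta\mapsto-\eta$, which amounts to exchanging the two clocks. A site outside
a cube has at most one neighbour inside. This proves {\bf(H1)}.

We also use the flip dynamics of periodic height functions in a \emph{field}
$E$, a smooth function on $[0,3]\times\T^2$. At time $s\le3L^2$, the upward
and downward flips at $x$ are attempted at the rates
\begin{equation}\label{eq:rates}
 \exp\Big(\pm\frac A{2L^2}E\Big(\frac s{L^2},\frac xL\Big)\Big).
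\end{equation}
An upward (downward) attempt gives $h(x)$ its largest (smallest) admissible
value, which is a non-decreasing function of $h$. Coupling the attempts, the
process is therefore monotone in the initial condition and in $E$. From a
deterministic initial condition its law at any time is positively
associated~\cite{Har77}. Indeed, the covariance of two bounded increasing
functions is the expected time integral of the carr\'e du champ of their
backward evolutions. These are increasing, and all jumps are between
comparable states.

\subsection{Macroscopic stability -- (H2)}

We adapt the penalisation to the singular directions, as in~\cite{GSS95}.
Suppose that $f>g$ at some point with $t<T$. For $\eps$ small, the function
\[
 f(t,u)-g(t',u')-K\sum_i(u_i-u_i')^4-K(t-t')^2-\frac\eps{T-t}
\]
has a maximum on $([0,T)\times\R^3)\times([0,T]\times\R^3)$ which is bounded
below by a positive constant independent of $K$. By semicontinuity and the
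initial condition, for $K$ large it is attained at a point with
$0<t,t'<T$. Let $\alpha':=2K(t-t')$, $\alpha:=\alpha'+\eps(T-t)^{-2}$ and
$P_i:=4K(u_i-u_i')^3$.

If $P$ is not regular, condition (b) for $f$ and for $-g$ gives
$\alpha\le0\le\alpha'$, which is absurd.

If $P$ is regular, apply the theorem of sums \cite[Theorem~3.2]{CIL92} in the
space-time variables. It gives matrices $\mathbf X,\mathbf Y$ such that
$((\alpha,P),\mathbf X)$ is in the closure of the second order superjets of
$f$ at $(t,u)$, $((\alpha',P),\mathbf Y)$ is in the closure of the subjets of
$g$ at $(t',u')$, and
$\operatorname{diag}(\mathbf X,-\mathbf Y)\le\mathbf A+\mathbf A^2$, where
$\mathbf A$ is the Hessian of the penalisation. Since $\mathbf A$ annihilates
simultaneous spatial translations, the spatial blocks satisfy $X\le Y$. By
(a) and {\bf(H0)}, $\alpha\le F(P,X)\le F(P,Y)\le\alpha'$, which is again
absurd.\qed

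\subsection{Consistency estimate at regular normals -- (H3)(a)}

The ansatz is a periodic interface, driven by a weak field along a prescribed
profile. We first compute its response in an averaged sense, then pointwise.

Let $\rho_L\to\rho$, and write $\mu,\sigma''$ for the values at $\rho$. Let
$v$ be smooth on $[0,3]\times\T^2$, with $v(0,\cdot)=0$ and $v(3,\cdot)$
constant. Assume that its Fourier coefficients vanish off the set
$\mathcal Z:=\bigcup_k\Z\ell_k$. Define
\begin{equation}\label{eq:E}
 E:=\mu^{-1}\partial_tv-\sigma'':\nabla^2v .
\end{equation}
Let $\mathbb Q$ be the law of the process \eqref{eq:rates} started from
$\pi_L$, with $h_0(0)=0$.

\begin{lemma}\label{lem:resp}
Let $B_L$ be events on which $h_0$ is flat, with
$\mathbb Q(B_L)\ge e^{-o(A^2)}$, and let
$\mathbb Q':=\mathbb Q(\,\cdot\,|B_L)$. Let $t_L\to t$, and let $\Lambda_L$ be
lattice squares such that $\Lambda_L/L$ converges to a square $\Lambda$ of
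side in $(0,1)$. Then
\[
 \frac1{A|\Lambda_L|}\,\E_{\mathbb Q'}\sum_{x\in\Lambda_L}
 \big(h_{L^2t_L}(x)-q\cdot x\big)\longrightarrow
 \frac1{|\Lambda|}\int_\Lambda v(t,y)\dd y .
\]
\end{lemma}

\begin{proof}
We may pass to subsequences throughout. We use forward and backward
martingales, as in~\cite{LZ88}.

\emph{Step 1: the two drifts.} Let $\mathbb P$ be the stationary and
reversible law with zero field. For a time-dependent family $\omega$, let
$J(\omega)$ be the sum of its values on the edges crossed by the path, with a
minus sign for downward jumps. Set
\[
 S(\omega):=\int_0^{3L^2}\dv\omega(s,h_s)\dd s,\qquad M:=J-S,\qquad
 \widehat M:=-J-S .
\]
Thus $\widehat M$ is the functional $M$ of the reversed path. With
$\phi(r):=e^r-1-r$, let
\[
 \Gamma(\omega):=\int_0^{3L^2}\sum_x\big[\phi(\omega_x(s,h_s))1_{U_x^+}
 +\phi(-\omega_x(s,h_s-1_x))1_{U_x^-}\big]\dd s .
\]
Both $e^{M-\Gamma}$ and $e^{\widehat M-\Gamma}$ have $\mathbb P$-mean one.

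Let $\mathbf H:=L^2([0,3]\times\T^2;\cH)$. A \emph{test element} $\varphi$ is
a finite sum of products $\psi(t,y)g$, where $g$ is a local form and $\psi$
is bounded, measurable, and continuous in $y$. Such a product defines the
family $\varphi_x^L(s,h):=AL^{-2}\psi(s/L^2,x/L)g_x(h)$, and we extend this by
linearity. We identify $E$ with $E\cdot1$. Then $\mathrm d\mathbb
Q/\mathrm d\mathbb P=e^{(M-\Gamma)(E^L/2)}$, whose second moment is at most
$e^{CA^2}$. The same bound holds for $\mathbb Q'$. Consequently the time
marginals of $\mathbb Q'$ are tame, uniformly in time, and the relative
entropy $\operatorname{Ent}(\mathbb Q'|\mathbb P)$ is $O(A^2)$. We may assume
that it equals $(\mathsf e+o(1))A^2$.

The entropy inequality gives
\begin{equation}\label{eq:ent}
 \E_{\mathbb Q'}M(\omega),\ \E_{\mathbb Q'}\widehat M(\omega)\ \le\
 (\mathsf e+o(1))A^2+\E_{\mathbb Q'}\Gamma(\omega).
\end{equation}
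Applying it to $\pm\omega/\delta$, we find that if $\sup|\omega|\to0$ and
$\E_{\mathbb Q'}\Gamma(\omega)\le\delta^2A^2$ for a fixed $\delta>0$, then
\begin{equation}\label{eq:small}
 |\E_{\mathbb Q'}J(\omega)|+|\E_{\mathbb Q'}S(\omega)|\le C\delta A^2
 \quad\text{for $L$ large}.
\end{equation}
By Lemma~\ref{lem:tame}(i),
$A^{-2}\E_{\mathbb Q'}\Gamma(\varphi^L)\to\|\varphi\|^2$. So, along a
subsequence, there are $\beta,\widehat\beta\in\mathbf H$ such that
\[
 A^{-2}\E_{\mathbb Q'}M(\varphi^L)\to\langle\beta,\varphi\rangle,\qquad
 A^{-2}\E_{\mathbb Q'}\widehat M(\varphi^L)\to\langle\widehat\beta,\varphi\rangle
\]
for all test elements. Optimising \eqref{eq:ent} over $\varphi$ gives
$\|\beta\|^2\le4\mathsf e$ and $\|\widehat\beta\|^2\le4\mathsf e$. On the
other hand $\operatorname{Ent}(\mathbb Q'|\mathbb Q)=o(A^2)$, so
\[
 4\mathsf e=2\langle\beta,E\rangle-\|E\|^2=\|\beta\|^2-\|\beta-E\|^2 .
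\]
Hence $\beta=E$ and $\|\widehat\beta\|\le\|\beta\|$. Set
$\mathbf c:=(\beta-\widehat\beta)/2$ and
$\mathbf a:=(\beta+\widehat\beta)/2$. These represent the limits of $J$ and
of $-S$, and
\begin{equation}\label{eq:ca}
 \mathbf c+\mathbf a=E,\qquad\langle\mathbf c,\mathbf a\rangle\ge0 .
\end{equation}

\emph{Step 2: the current is harmonic.} Let $\psi$ be smooth and $G$ local.
The family $(\psi\,\mathrm dG)^L$ differs by $O(AL^{-3})$ from the gradient of
the function $AL^{-2}\sum_x\psi(s/L^2,x/L)G_x$. The functional $J$ of this
gradient telescopes and is $O(A)$. By \eqref{eq:small}, $\mathbf c(t,y)$ is
orthogonal to the exact forms for almost every $(t,y)$.

Similarly, $(\psi\curl_x^*G)^L$ differs by $O(AL^{-3})$ from a superposition
of flows around the four-cycles generated by two flips at sites $x'$ and
$x'+x$, with weights $AL^{-2}\psi(s/L^2,x'/L)G_{x'}$. Such a superposition
has zero divergence. Hence $\mathbf a(t,y)$ is closed.

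By \eqref{eq:ca}, $\mathbf c(t,y)$ is closed too, and so harmonic.
Proposition~\ref{prop:hodge} gives $\mathbf c=V\xi^*/\mu$, where
$V(t,y):=\langle\mathbf c(t,y),1\rangle_{\cH}$. With $a:=E-V/\mu$, we get
\begin{equation}\label{eq:Va}
 \langle\mathbf a(t,y),j^k\rangle_{\cH}=m_k\,a(t,y),\qquad\iint Va\ge0 .
\end{equation}
Let $w(t,\cdot):=\int_0^tV$. Taking $\varphi=1_{[0,t]}\chi(y)\cdot1$ and using
that $h_0$ is flat, we obtain for continuous $\chi$, boundedly in $t$,
\begin{equation}\label{eq:w}
 A^{-1}L^{-2}\,\E_{\mathbb Q'}\sum_x\chi(x/L)\big(h_{L^2t}(x)-q\cdot x\big)
 \longrightarrow\int\chi\,w(t,\cdot).
\end{equation}
By \eqref{eq:small}, the same holds with $t_L$ and the indicator of
$\Lambda_L$ on the left, and $\chi=1_\Lambda$ on the right. It remains to show
that $w=v$.

\emph{Step 3: identification.} The convergence
$A^{-2}\E_{\mathbb Q'}S(\varphi^L)\to-\langle\mathbf a,\varphi\rangle$ extends
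to $\varphi=\psi j^k$. Indeed $\min(j^k,K)$ is local. By
Lemma~\ref{lem:flow} and \eqref{eq:small}, the remainder restricted to
$\{j^k\le L\}$ contributes $O(K^{-1/4})$. The rest is polynomially bounded in
$L$, and vanishes outside a negligible event.

Take for $\psi$ a function of time multiplied by the cosine or the sine of
$2\pi\kappa\cdot y$, where $\kappa=n\ell_k$. Combining \eqref{eq:wilson},
\eqref{eq:mk}, \eqref{eq:Va} and \eqref{eq:w}, the Fourier coefficients
satisfy
\[
 \hat a(t,\kappa)=\lambda_\kappa\hat w(t,\kappa),\qquad
 \lambda_\kappa:=4\pi^2\,\kappa\cdot\sigma''\kappa,\qquad\kappa\in\mathcal Z .
\]
So for $\kappa\in\mathcal Z$ we have
$\partial_t\hat w=\mu\hat E-\mu\lambda_\kappa\hat w$. By \eqref{eq:E},
$\hat v$ solves the same equation with the same initial value, and so
$\hat w=\hat v$ on $\mathcal Z$. Off $\mathcal Z$ we have $\hat E=0$, hence
$\hat a=-\hat V/\mu$. The inequality in \eqref{eq:Va} becomes
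\[
 0\le\frac12\sum_{\kappa\in\mathcal Z}\lambda_\kappa|\hat v(3,\kappa)|^2
 -\frac1\mu\sum_{\kappa\notin\mathcal Z}\int_0^3|\hat V(t,\kappa)|^2\dd t .
\]
The first sum vanishes because $v(3,\cdot)$ is constant. So $\hat V=0$ off
$\mathcal Z$, and $w=v$.
\end{proof}

We now choose the profile. Fix a smooth $1$-periodic function $\varrho$ with
$\varrho(r)=r^2$ for $|r|\le1/4$. Fix a smooth function $\vartheta$ which
vanishes at $0$ and $3$ and equals $1$ on $[1,2]$. For $b\in\R$ and a
symmetric $2\times2$ matrix $X$, write
$\frac12y\cdot Xy=\sum_kc_k(\ell_k\cdot y)^2$ and set
\[
 v(t,y):=\vartheta(t)\Big[b(t-2)+\sum_kc_k\,\varrho(\ell_k\cdot y)\Big].
\]
For $t\in[1,2]$ and $|y|_\infty\le1/8$ we then have
\begin{equation}\label{eq:local}
 v=b(t-2)+\tfrac12y\cdot Xy,\qquad \mu E=b-\mu\,\sigma'':X .
\end{equation}

\begin{proposition}\label{prop:point}
Let $(\rho,X,b)$ range in a compact set, with $\rho\in\cT$, and let
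$\eps,n>0$. Start the process \eqref{eq:rates}--\eqref{eq:E} from
$h_0(x)=\lfloor q\cdot x\rfloor$, where $q=q(\rho,L)$. For $L$ large,
uniformly in $(\rho,X,b)$ and $A$, with probability at least $1-L^{-n}$,
\[
 |h_{L^2t}(x)-q\cdot x-Av(t,x/L)|\le\eps A\qquad
 \text{for all }t\le3\text{ and all }x .
\]
\end{proposition}

\begin{proof}
Suppose that this fails along a sequence $L\to\infty$. We may assume that the
parameters converge to some $(\rho,X,b)$, with associated functions $v$ and
$E$. The probability that a site makes $\eps A/4$ attempts in a unit of time
is smaller than any power of $L$. By a union bound there are then $t_L\to t$
and $x_L$, with $x_L/L\to y$, such that
\[
 h_{L^2t_L}(x_L)-q\cdot x_L\ge A\big(v(t,y)+\eps/2\big)
\]
has probability at least $L^{-n-5}$, or else the same holds for the symmetric
downward deviation. The two cases are treated alike, and we take the first.

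Let $\kappa>0$ be small. The field $E+\kappa$ corresponds by \eqref{eq:E} to
the profile $v':=v+\kappa\mu t$. For $\delta$ small and $L$ large, it
dominates all the translates by at most $2\delta$ of the field used at stage
$L$. Also $\lfloor q\cdot(x-x')\rfloor+\lfloor q\cdot x'\rfloor\le\lfloor
q\cdot x\rfloor$. By monotonicity, the process $h'$ with field $E+\kappa$
started from $\lfloor q\cdot x\rfloor$ satisfies
\[
 h'_{L^2t_L}(x)-q\cdot x\ge A\big(v(t,y)+\eps/2\big)-1
\]
with probability at least $L^{-n-5}$, for each $x\in x_L+[0,\delta L]^2$. By
positive association, this holds simultaneously at the $m^2$ points of the
grid of Lemma~\ref{lem:tame}(iii) with probability at least $e^{-C\log^5L}$.

Let $\mathbb Q$ be the law with field $E+\kappa$ started from $\pi_L$. Let
$B_L$ be the event that $h_0$ is flat and that the grid average of
$h_{L^2t_L}-q\cdot x$ is at least $A(v(t,y)+\eps/3)$. On flat initial data the
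process dominates $h'-\lceil\log^3L\rceil$, so
$\mathbb Q(B_L)\ge\frac12e^{-C\log^5L}=e^{-o(A^2)}$. The marginals of
$\mathbb Q(\,\cdot\,|B_L)$ are tame, and the averages over the grid and over
the square always differ by at most $CL$. By Lemma~\ref{lem:tame}(iii), the
conditional mean of the average over the square is therefore at least
$A(v(t,y)+\eps/4)$. For $\kappa$ and $\delta$ small, this contradicts
Lemma~\ref{lem:resp} applied to $v'$.
\end{proof}

\begin{proof}[Proof of {\bf(H3)}{\rm(a)}]
The signs of the $\partial_i\psi$ are constant on $\cQ$. Reflecting the axes,
we take them all negative. Let $L:=\lfloor N^{0.51}\rfloor$ and $A:=L^2/N$,
which lies in the allowed range.

\emph{The barriers.} Let $s_1$ be an integer and $z_0$ a site, with
$(s_1/N^2,z_0/N)$ within $N^{-2}$ of $\cQ'$. At this point let
$P=\nabla\psi$, let $\rho$ and $\mathbf t_i$ be as in \eqref{eq:F}, and set
\[
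 b_0:=\partial_t\psi/|P|_1,\qquad
 (X_0)_{ij}:=\mathbf t_i\cdot\nabla^2\psi\,\mathbf t_j/|P|_1\quad(i,j=1,2).
\]
By hypothesis $b_0-\mu\,\sigma'':X_0$ is bounded below by a positive constant.
So there is $\theta>0$, independent of $(s_1,z_0,N)$, such that
$b:=b_0-\theta$ and $X:=X_0+\theta\,\mathrm{Id}$ satisfy
$b\ge\mu\,\sigma'':X$. Let $\eps:=\theta/1000$. Let $h$ be the process of
Proposition~\ref{prop:point} for $(\rho,X,b)$, and define the down-set
\[
 I_s:=z_0+I\big(h_{s-s_1+2L^2}-\lceil2\eps A\rceil\big),\qquad
 s_1-L^2\le s\le s_1 .
\]
Use the coordinates $z=z_0+n\one-(x_1,x_2,0)$, and call \emph{column} $x$ the
set of sites with a given $x$. During this time window and for
$|x|_\infty\le L/8$, the field is non-negative by \eqref{eq:local}. We can
therefore drive column $x$ as follows. Upward attempts occur at the $+$ rings
of its lowest site outside $I_s$, and at additional independent times.
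Downward attempts occur at an independent thinning of the $-$ rings of its
highest site in $I_s$. All remaining attempts are independent of the Ising
clocks. There are $O(N^5)$ pairs $(s_1,z_0)$. So with probability at least
$1-N^{-2}$ the bound of Proposition~\ref{prop:point} holds for all of them,
and we work on this event.

\emph{First contact.} Let $\Theta:=\sup_{\cQ\setminus\cQ'}(f^N-\psi)$, and
suppose that $f^N-\psi>\Theta$ somewhere in $\cQ$. Let $s_0$ be the infimum of
the microscopic times at which this happens. By right continuity there is
$z_0$ with $(s_0/N^2,z_0/N)\in\cQ'$ and $f^N-\psi\ge\Theta$ at that point. Let
$s_1:=\lceil s_0\rceil$, and consider the Ising droplet
$D_s:=\{z:\eta^N_s(z)\ge\eta^N_{s_0}(z_0)\}$. It contains $z_0$ at time
$s_0$. For $s<s_0$ its part in $\cQ$ lies in the set where
$\psi(s/N^2,z/N)\ge\psi(s_0/N^2,z_0/N)$.

Let $\Lambda:=\{|x|_\infty\le L/8,\ |n|\le L\}$, $y:=x/L$ and
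$t:=2+(s-s_1)/L^2$. By the implicit function theorem, within $\Lambda$ this
last set is $\{n\le g(s,x)\}$, where, uniformly for $t\in[1,2]$,
\[
 g(s,x)=\rho\cdot x+A\big(b_0(t-2)+\tfrac12y\cdot X_0y+o(1)\big).
\]
The height of $I_s$ minus $g$ therefore equals
$A(\theta(2-t)+\frac12\theta|y|^2-2\eps)$, up to an error at most
$(\eps+o(1))A$. This difference is positive at $t=1$, and also when
$|x|_\infty>L/8-1$. The top of $\Lambda$ is outside $D_s$ and its bottom is
inside $I_s$. So $D_s\subset I_s$ holds on $\Lambda$ at time $s_1-L^2$, and on
the inner boundary of $\Lambda$ at all later times $s<s_0$.

The inclusion is preserved by each update in the interior of $\Lambda$.
Indeed, a site outside the down-set $I_s$ has its three upper neighbours
outside $I_s$. It can join $D_s$ only at a $+$ ring, and only if its three
lower neighbours are in $I_s$, in which case it also joins $I_s$. A site
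leaves $I_s$ only at a $-$ ring, and only if its three upper neighbours are
outside $I_s$, in which case it is not in $D_s$ afterwards. Hence
$z_0\in I_{s_0}$. But the height of $I_{s_0}$ at $x=0$ is at most
$-(\eps-o(1))A<0$, a contradiction.
\end{proof}

\subsection{Consistency estimate at singular normals -- (H3)(b)}

The cube is eroded from its eight corners. Each erosion is a reversible
dynamics as long as it does not meet the others, but thin tails run along the
edges and do meet on the diffusive time scale. We therefore compare the
droplet with a slowly shrinking cube, which absorbs these tails. An iteration
over scales, in the spirit of De Giorgi, shows that the erosion never reaches
the middle planes of the shrinking cube.

Let the cube be $[1,2M]^3$, let the starting time be $0$, and let $D_s$ be the
droplet. Set $\eps:=C_0\tau<1$ and
$d_s:=\lfloor\eps\lfloor s\rfloor/M\rfloor$, so that $d_s\le C_0\tau^2M$ for
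$s\le\tau M^2$. Let $\zeta$ be the first time $s$ at which $D_s$ misses a site
of $(d_s,2M-d_s]^3$ having a coordinate in $\{M,M+1\}$. Consider the statement
\begin{quote}
$\mathcal A(k,r)$: for all $s\le\min(\zeta,\tau M^2)$, the droplet $D_s$
contains every $z\in[1,M]^3$ with $z_1>r$, $z_2>d_s$, $z_3>d_s$ and
$(z_2-d_s)(z_3-d_s)>k^2$.
\end{quote}
Let $r_0:=\lceil\eps\tau M\rceil$. The statement $\mathcal A(M,r_0)$ is
vacuously true.

\begin{lemma}\label{lem:step}
There is an absolute constant $K$ with the following property. For
$1\le k\le M$ and an integer $r\ge r_0$, let
\[
 \varpi:=(M/k)^{1/4},\qquad T:=1+\min\big(\tau M^2,\lceil2kM/\eps\rceil\big),
 \qquad r':=\lceil K\varpi\sqrt T\rceil .
\]
For $M$ large, outside an event of probability at most
$M^Ce^{-c\sqrt M/\log M}$, the statement $\mathcal A(k,r)$ implies
$\mathcal A(k/2,r+r')$.
\end{lemma}

\begin{proof}
Fix an integer $t\le\tau M^2$. Let $d:=d_t$ and
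$t_0:=\max(0,t-\lceil2kM/\eps\rceil)$, and define
\[
 \mathcal R:=\{z:\ r<z_1\le M,\ \ d<z_2,z_3\le M,\ \ (z_2-d)(z_3-d)\le k^2\}.
\]
Let $\Lambda_s$, for $t_0\le s<t+1$, be the process on the down-sets of the
poset $\mathcal R$ which starts from $\emptyset$ and evolves as follows. A
minimal site of $\mathcal R\setminus\Lambda_s$ is added at its $-$ rings, and
a maximal site of $\Lambda_s$ is removed at its $+$ rings.

\emph{Comparison.} Assume $\mathcal A(k,r)$. We claim that
$\mathcal R\setminus\Lambda_s\subset D_s$ for all $s\le\min(\zeta,\tau M^2)$
in this time interval. At time $t_0$ we have $\mathcal R\subset D_{t_0}$.
This is clear if $t_0=0$. Otherwise $d-d_{t_0}\ge k$, and it follows from
$\mathcal A(k,r)$. Before time $\zeta$, an upper neighbour of a site of
$\mathcal R$ which is not in $\mathcal R$ belongs to the droplet: either it
has a coordinate $M+1$, or $\mathcal A(k,r)$ applies to it, since $d_s\le d$.

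So, as long as the claim holds, a site of $\mathcal R\setminus\Lambda_s$ has
its three upper neighbours in $D_s$, and a fourth neighbour there unless it is
minimal. It can leave $D_s$ only if it is minimal and at a $-$ ring, and then
it joins $\Lambda_s$. A maximal site of $\Lambda_s$ also has its three upper
neighbours in $D_s$, so it belongs to the droplet after a $+$ ring. This
proves the claim.

If $\Lambda_s$ contains a site with $z_1>r+r'$ and $(z_2-d)(z_3-d)>k^2/4$,
then $|\Lambda_s|>V:=r'k^2/4$. It remains to bound the probability that
$|\Lambda_s|$ ever exceeds $V$.

\emph{Counting.} Let $\ell:=\log(4eM/k)$. A down-set of $\mathcal R$ is
described by the lengths of its rows parallel to $\hat e_1$. These rows are
indexed by a subset of $\{(i,j)\in[1,M]^2:ij\le k^2\}$. The latter set is
covered by its lines $i=\text{const}\le k$ and $j=\text{const}\le k$. Each of
these lines has between $k/2$ and $M$ elements, and together they have
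$n\le Ck^2\ell$ elements. Along a line with $b$ elements the row lengths are
monotone, which leaves at most $\binom{M+b}b\le e^{b\ell}$ possibilities. So
there are at most $e^{Ck^2\ell^2}$ states, and at most $2n$ moves from each.

\emph{A heat kernel bound.} We use the method of Davies~\cite{Dav87}. The
generator of $\Lambda_s$ is symmetric for the counting measure. Conjugate it
by $e^{\theta|\Lambda|}$ with $0\le\theta\le1$. The resulting quadratic form
is at most $2n(\cosh\theta-1)\le2n\theta^2$ times the squared norm. Hence the
probability of being in a given state $\Lambda$ after a time at most $T$ is
at most $\exp(2n\theta^2T-\theta|\Lambda|)$. Take
$\theta:=\varpi/(\ell\sqrt T)$, which is at most $1$ since $T\ge M$. Then
\[
 \mathbb P(|\Lambda_s|\ge V-1)\le
 \exp\Big(Ck^2\ell^2+\frac{Ck^2\varpi^2}\ell-\frac{Kk^2\varpi^2}{4\ell}+1\Big)
 \le\exp\Big(-\frac{k^2\varpi^2}\ell\Big)
\]
for $K$ large, because $\ell^3\le C\varpi^2$. The right side is at most
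$e^{-c\sqrt M/\log M}$. Multiplying by $2nT$ bounds the expected number of
jumps into $\{|\Lambda|>V\}$. A union bound over $t$ concludes the proof.
\end{proof}

Apply the lemma to $k=M,M/2,\dots$, until $k<1$. Split the sum of the
increments $r'$ at $k=\eps\tau M$. It is at most
\[
 CK\sum_{k\ge\eps\tau M}M\sqrt\tau\Big(\frac Mk\Big)^{1/4}
 +CK\sum_{k<\eps\tau M}\frac M{\sqrt\eps}\Big(\frac kM\Big)^{1/4}+o(M)
 \le CKM\Big(\frac\tau\eps\Big)^{1/4}+o(M).
\]
Since $\tau/\eps=1/C_0$ and $r_0\le M/C_0+1$, the final value of $r$ is below
$M/2$ when $C_0$ is large. Repeat the argument for the images under the
symmetries of the cube. With probability at least $1-e^{-M^{1/3}}$, for all
$s\le\min(\zeta,\tau M^2)$ the droplet contains every site of
$(d_s,2M-d_s]^3$ which is at distance more than $M/2$ from two opposite faces
of $[1,2M]^3$. This rules out $\zeta\le\tau M^2$, and proves
{\bf(H3)}(b).\qed

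\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:mcf}]
The properties of $\mu$ are in Proposition~\ref{prop:hodge}, and
Theorem~\ref{thm:abs} applies. For $N$ large, $D_0^N$ lies between
$\{\eta_0^N\ge\delta/2\}$ and $\{\eta_0^N\ge-\delta/2\}$. By {\bf(H1)} these
inclusions persist in time, and the uniform convergence $f^N\to f$ gives
\eqref{eq:incl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:life}]
\emph{The zero level set.} Let $1<\lambda<2$ and
$\theta(r):=\max(1-\lambda+\lambda r,-1)$, so that
$f_0(\lambda u)=\theta(f_0(u))$. By {\bf(H1)} and Theorem~\ref{thm:abs},
$\theta\circ f$ is the solution with datum $\theta\circ f_0$. So is
$f(\lambda^2t,\lambda u)$, by the homogeneity of $F$. Hence the parabolic
dilation by $\lambda$ maps $\{f=0\}$ into $\{f=1-\lambda\}$. These uncountably
many dilates are disjoint, so $\{f=0\}$ has measure zero.

\emph{Existence of the limit.} Define $T_r$ for real $r>0$. It is
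non-decreasing in $r$. Let $\alpha\le\alpha'$ be the lower and upper limits of
$T_r/r^2$, and let $\mathsf m(t):=\max f(t,\cdot)$. For $0<\lambda<2$, we have
$T_{\lambda N}>N^2t$ if and only if $\max f^N(t,\cdot)\ge1-\lambda$. Therefore
$t<\alpha'$ implies $\mathsf m(t)\ge0$. In turn, $\mathsf m(t)\ge0$ implies
$t\le\lambda^2\alpha$ for every $\lambda\in(1,2)$. This gives
$\alpha=\alpha'=t_*(\mathcal K)$. The limit is positive because $\mathsf m$ is
continuous and $\mathsf m(0)=1$.

\emph{Finiteness.} Let $\mathcal K\subset(-R,R)^3$, and let $\overline\chi$ be
the upper limit of the rescaled indicators of the droplets. By Step 1 of
Section~\ref{sec:abs} it satisfies (a). Let $u^0:=-2R\one$. For
$u\in[-R,R]^3$ the vector $u^0-u$ stays in a compact set of regular vectors.
Since $\mu>0$, there is $c>0$ such that
$F(2(u^0-u),-2\,\mathrm{Id})\le-2c$ there. For $T,\eps>0$, maximise
\[
 -\psi(t,u):=|u-u^0|^2+ct-\frac\eps{T-t}
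\]
on the set $\{\overline\chi=1,\ t<T\}$. A maximiser is a local maximum of
$\overline\chi-\psi$. If it had $t>0$, then (a) would give
$-c<\partial_t\psi\le-2c$. So it has $t=0$. Letting $\eps\to0$ and
$T\to\infty$, we find $ct\le27R^2$ on $\{\overline\chi=1\}$. Hence
$t_*(\mathcal K)\le27R^2/c$.
\end{proof}

\end{document}
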